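\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator*{\osc}{osc}

\title{\bf Second derivatives of $p$-harmonic functions in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Solutions of the $p$-Laplace equation in $\R^n$, $n\ge3$, are known to have square
integrable second derivatives under the Cordes condition $p<3+\frac{2}{n-2}$. We remove
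this restriction in dimension three. For every $1<p<\infty$ we show that
$|Du|^{-1/2}Du\in W^{1,2}_{\loc}$, and that $u\in W^{2,q}_{\loc}$ for some $q>2$. The proof
uses power test functions, like those of Kalita's method, at their endpoint exponent. There the
only term without a sign is the total curvature of the level sets, which is controlled
by the maximum principle. For the Dirichlet problem with $C^3$ data, part of the estimate
is independent of $p$ and yields $|Du|^{1/2}\in W^{1,2}$ for infinity harmonic functions.
We do not treat dimensions $n\ge4$, nor infinity harmonic functions with rough boundary
values.
\end{abstract}

\section{Introduction}

Weak solutions of the $p$-Laplace equation
\begin{equation}\label{plap}
\diverg\big(|Du|^{p-2}Du\big)=0\qquad\text{in }\Omega\subset\R^n,\qquad 1<p<\infty,
\end{equation}
are called $p$-harmonic. They belong to $C^{1,\alpha}_{\loc}(\Omega)$ for some
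$\alpha\in(0,1)$ depending on $n$ and $p$, and they are smooth where $Du\neq0$, see
\cite{DiB,Lewis}. Much less is known about their second derivatives across the critical
set. In the plane, quasiregularity of the complex gradient gives $u\in W^{2,2}_{\loc}$
for all $p$, and the optimal regularity was found by Iwaniec and Manfredi \cite{IM}.

In higher dimensions the available results require the equation to be close enough to
the Laplace equation. Manfredi and Weitsman \cite{MW} obtained $W^{2,2}$-regularity from
the Cordes condition. Weighted versions were proved by Dong, Peng, Zhang and Zhou
\cite{DPZZ} and then by Sarsa \cite{Sarsa}, whose range is the largest known to us.

\begin{theorem}[\cite{MW,DPZZ,Sarsa}]\label{thm-known}
Let $u$ be $p$-harmonic in $\Omega\subset\R^n$, $n\ge3$. Then
$|Du|^{\sigma}Du\in W^{1,2}_{\loc}(\Omega,\R^n)$ whenever
$2\sigma+2>(p-1)\frac{n-2}{n-1}$. In particular, $u\in W^{2,2}_{\loc}(\Omega)$ if
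$p<3+\frac{2}{n-2}$.
\end{theorem}

For $n=3$ this gives second derivatives in $L^2$ if $p<5$, and the admissible exponents
$\sigma>(p-5)/4$ deteriorate as $p$ grows. As far as we know, it has remained open in
every dimension $n\ge3$ whether $u\in W^{2,2}_{\loc}$ for all $p$.

The situation is similar for the limit equation $D^2u\,Du\cdot Du=0$, whose viscosity
solutions are called infinity harmonic. Aronsson's solution $|x_1|^{4/3}-|x_2|^{4/3}$ is
not in $W^{2,2}_{\loc}$. Koch, Zhang and Zhou \cite{KZZ} proved that in the plane one
nevertheless has $|Du|^\beta\in W^{1,2}_{\loc}$ for all $\beta>0$. For $n\ge3$ the only
results of this type that we recall are those of Peng, Zhang and Zhou for potentials in
convex rings.

In this paper we prove two results in dimension three. We write
\[
V(\xi):=|\xi|^{-1/2}\xi,\qquad V(0):=0 .
\]

First, we answer the question on second derivatives. The following statement is deduced
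from Theorem~\ref{thm-main}, which covers a general class of isotropic equations.

\begin{theorem}\label{thm-model}
Let $1<p<\infty$ and let $u$ be $p$-harmonic in an open set $\Omega\subset\R^3$. Then
$V(Du)\in W^{1,2}_{\loc}(\Omega,\R^3)$, and for all concentric balls
$B_r\subset B_{2r}\Subset\Omega$
\begin{equation}\label{est-model}
\int_{B_r}|D V(Du)|^2\,dx\le \frac{c\,\Lambda^2}{r^2}\int_{B_{2r}}|Du|\,dx,
\qquad \Lambda=\max\Big\{p-1,\frac1{p-1}\Big\},
\end{equation}
with an absolute constant $c$. Moreover, $|Du|^\sigma Du\in W^{1,2}_{\loc}$ for all
$\sigma\ge-\frac12$, and
\[
u\in W^{2,q}_{\loc}(\Omega)\qquad\text{with}\quad q=2+\frac{\alpha}{1-\alpha},
\]
where $\alpha\in(0,1)$ is any local H\"older exponent of $Du$.
\end{theorem}

Second, for regular boundary values we obtain an estimate up to the boundary which
survives the limit $p\to\infty$.

\begin{theorem}\label{thm-infty}
Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary and let
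$\varphi\in C^3(\overline\Omega)$. For $2\le p\le\infty$ let $u_p$ be the $p$-harmonic
function with boundary values $\varphi$. There is a constant $C$, depending only on
$\Omega$ and $\|\varphi\|_{C^3(\overline\Omega)}$, such that:
\begin{enumerate}
\item[(i)] for $2\le p<\infty$ we have $V(Du_p)\in W^{1,2}(\Omega,\R^3)$ and
\[
\int_\Omega\big|D|Du_p|^{1/2}\big|^2dx+\frac1p\int_\Omega|DV(Du_p)|^2dx\le C;
\]
\item[(ii)] $|Du_\infty|^{1/2}\in W^{1,2}(\Omega)$, with
\[
\int_\Omega\big|D|Du_\infty|^{1/2}\big|^2dx\le C
\qquad\text{and}\qquad
Du_\infty\cdot D|Du_\infty|^{1/2}=0\quad\text{a.\,e. in }\Omega .
\]
\end{enumerate}
\end{theorem}

Our test functions resemble those in the method of Kalita \cite{Kalita}, which Beck and Flandoli
\cite{BF} extended to stochastic parabolic systems. One compares the differentiated
equation with the Laplacian and tests it with a regularized power $v=|Du|^sDu$. For
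$s>-1$ the principal term is bounded below by the angle inequality
\begin{equation}\label{angle}
D^2u\cdot Dv\ge\Big(1-\Big(\frac{s}{2+s}\Big)^2\Big)^{1/2}|D^2u|\,|Dv|,
\end{equation}
see \cite[Section~3.4]{BF}. The remainder is then absorbed pointwise if the dispersion of
the coefficients is small. The restriction in Theorem~\ref{thm-known} has the same origin.

We use this test function at the endpoint $s=-1$, where the constant in \eqref{angle}
vanishes. In three dimensions the only term without a sign is $|Du|^{s+2}K$, where $K$ is
the Gauss curvature of the level sets. For $s=-1$ its weight is exactly the one in the
coarea formula. By the maximum principle no level surface closes up inside a ball, and
hence the Gauss--Bonnet theorem bounds this term by boundary quantities, however large
the dispersion is.

The combination of a Bochner identity with the Gauss--Bonnet theorem on level sets is not
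ours. It is the basis of Stern's work \cite{Stern} on scalar curvature. It was used on
manifolds with boundary by Bray and Stern \cite{BS}, and for $p$-capacitary potentials
with $p<3$ by Agostiniani, Mantegazza, Mazzieri and Oronzio \cite{AMMO}. Our contribution
is to turn it into a regularity estimate for arbitrary local solutions and all $p$. We
have no control on the topology of the level sets or on the angle at which they meet the
boundary, and we replace such control by Fenchel's inequality.

Two problems are left open:
\begin{enumerate}
\item[(i)] $W^{2,2}$-regularity for $n\ge4$ and $p\ge3+\frac2{n-2}$, where the total scalar
curvature of a level set is no longer a topological quantity;
\item[(ii)] an interior version of Theorem~\ref{thm-infty}(ii), with no assumption on the
boundary values.
\end{enumerate}

\section{Setting and assumptions}

We consider integrands $F\in C^1([0,\infty))\cap C^\infty((0,\infty))$ with $F(0)=F'(0)=0$
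which satisfy, for some $\Lambda\ge1$,
\begin{equation}\label{assF}
F'(t)>0\qquad\text{and}\qquad \frac1\Lambda\le\frac{tF''(t)}{F'(t)}\le\Lambda
\qquad\text{for all }t>0 .
\end{equation}
Then $\xi\mapsto F(|\xi|)$ is strictly convex, $F(2t)\le2^{\Lambda+1}F(t)$, and $F$ grows at
least like $t^{1+1/\Lambda}$ at infinity. Equation \eqref{plap} corresponds to $F(t)=t^p/p$,
with $\Lambda$ as in \eqref{est-model}.

\begin{definition}
A function $u\in W^{1,1}(G)$ is a minimizer in the bounded open set $G$ if
\[
\int_GF(|Du|)\,dx<\infty\quad\text{and}\quad\int_GF(|Du|)\,dx\le\int_GF(|Du+D\psi|)\,dx
\quad\text{for all }\psi\in W^{1,1}_0(G).
\]
It is a local minimizer in $\Omega$ if it is a minimizer in every ball $B\Subset\Omega$.
\end{definition}

\noindent For $F(t)=t^p/p$ the local minimizers are the $p$-harmonic functions.

For a smooth function $u$ we set $w:=|Du|$. At points where $w>0$ we set $\nu:=Du/w$ and
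write, in an orthonormal basis whose last vector is $\nu$,
\begin{equation}\label{blocks}
D^2u=\begin{pmatrix}A&g\\ g^T&a\end{pmatrix},\qquad h:=\tr A .
\end{equation}
Thus $Dw=D^2u\,\nu=(g,a)$ and $\Delta u=h+a$. The matrix $A/w$ is the second fundamental
form of the level set through the point. In particular, for $n=3$,
\begin{equation}\label{gauss}
|A|^2-h^2=-2\det A=-2w^2K .
\end{equation}
Since $D^2u=0$ almost everywhere on $\{w=0\}$, all quotients by $w$ are set equal to zero
on this set.

For $0<\eps\le1$ we regularize the integrand by $F_\eps(\xi):=F(\sqrt{\eps+|\xi|^2})$, which
is smooth and convex. With $\tau:=\sqrt{\eps+w^2}$, its Euler--Lagrange equation is
\begin{equation}\label{reg}
\Delta u+\Big(\frac{\tau F''(\tau)}{F'(\tau)}-1\Big)\frac{D^2u\,Du\cdot Du}{\tau^2}=0 .
\end{equation}
This equation is uniformly elliptic, so its solutions obey the maximum principle. On
$\{w>0\}$ it reads
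\begin{equation}\label{hma}
h=-ma,\qquad m:=1+\Big(\frac{\tau F''(\tau)}{F'(\tau)}-1\Big)\frac{w^2}{\tau^2},
\end{equation}
and \eqref{assF} gives
\begin{equation}\label{mbounds}
\frac1\Lambda\le m\le\Lambda,\qquad |m-1|\le\frac{\Lambda w^2}{\eps}.
\end{equation}

If $G\subset\R^3$ is a bounded domain with smooth boundary $S=\partial G$, we denote by
$\nn$ the outer unit normal. The symbols $\nabla$, $\nabla^2$ and $\Delta_S$ stand for the
intrinsic gradient, Hessian and Laplacian on $S$, and $\cS=\nabla\nn$ is the second
fundamental form. Surface and length elements are omitted. The letter $c$ denotes absolute
positive constants.

\section{Preliminaries}

In this section we collect an approximation result, the identity satisfied by the test
functions, and a bound for the total curvature of level sets.

\subsection{Approximation by smooth solutions}

Let $G$ be a bounded domain with smooth boundary. For smooth boundary values, equation
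\eqref{reg} has a solution in $C^\infty(\overline G)$. This is the classical existence
theorem for uniformly elliptic equations whose coefficients are smooth functions of the
gradient \cite[Chapters~13--15]{GT}, followed by Schauder theory. By convexity the solution
minimizes $\int_GF_\eps(D\,\cdot\,)\,dx$ for its boundary values.

\begin{lemma}\label{lem-approx}
Let $u$ be a minimizer in $G$. Let $\psi_\eps\in W^{1,1}(G)$ have smooth boundary values,
and assume that
\[
\psi_\eps\to u\ \text{ in }W^{1,1}(G),\qquad
\limsup_{\eps\to0}\int_GF_\eps(D\psi_\eps)\,dx\le\int_GF(|Du|)\,dx .
\]
Then the solutions $u^\eps\in C^\infty(\overline G)$ of \eqref{reg} with the boundary values
of $\psi_\eps$ converge to $u$ weakly in $W^{1,1}(G)$.
\end{lemma}

\begin{proof}
We have
\[
\int_GF(|Du^\eps|)\,dx\le\int_GF_\eps(Du^\eps)\,dx\le\int_GF_\eps(D\psi_\eps)\,dx .
\]
Hence $Du^\eps$ is bounded in $L^{1+1/\Lambda}(G)$. Since $u^\eps-\psi_\eps\in W^{1,1}_0(G)$,
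the family $u^\eps$ is weakly precompact in $W^{1,1}(G)$, and every limit point lies in
$u+W^{1,1}_0(G)$. By lower semicontinuity the energy of a limit point does not exceed that
of $u$. By strict convexity the two functions coincide.
\end{proof}

\subsection{A technical lemma}

The next identity holds in every dimension. Its left-hand side is the principal term in
\eqref{angle} minus the deviation from the Laplace equation. Identities of this type also
underlie \cite{DPZZ,Sarsa}.

\begin{lemma}\label{lem-identity}
Let $u$ be smooth, $s\in\R$ and $\delta>0$. Set $W:=(w^2+\delta^2)^{1/2}$, $v:=W^sDu$ and
$X:=D^2u\,v-\Delta u\,v$. Then $\diverg X=D^2u\cdot Dv-\Delta u\,\diverg v$, and on
$\{w>0\}$
\begin{equation}\label{identity}
D^2u\cdot Dv-\Delta u\,\diverg v
=W^s\Big[\,|A|^2-h^2+\Big(2+s\frac{w^2}{W^2}\Big)\big(|g|^2-ha\big)\Big].
\end{equation}
\end{lemma}

\begin{proof}
The third derivatives of $u$ cancel in $\diverg X$, which gives the first claim. With
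$\theta:=sw^2/W^2$ we have $Dv=W^s(D^2u+\theta\,\nu\otimes Dw)$. By \eqref{blocks},
\begin{align*}
D^2u\cdot Dv&=W^s\big(|A|^2+2|g|^2+a^2+\theta(|g|^2+a^2)\big),\\
\Delta u\,\diverg v&=W^s(h+a)(h+a+\theta a).
\end{align*}
The difference of these expressions is \eqref{identity}.
\end{proof}

\begin{remark}
For a $p$-harmonic function we have $h=-(p-1)a$. If we put $\delta=0$ and use only
$|A|^2\ge h^2/(n-1)$, then the bracket in \eqref{identity} is positive definite precisely
when $2+s>(p-1)\frac{n-2}{n-1}$. This is the range of Theorem~\ref{thm-known}, with
$s=2\sigma$. Below this threshold the bracket is negative for the radial fundamental
solution. The level sets of that solution are spheres, and the next lemma exploits that
closed level surfaces cannot occur for solutions in a ball.
\end{remark}

\subsection{Total curvature of level sets}

We use two classical facts, see \cite{doC}. If $\Sigma$ is a compact oriented surface with
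smooth, possibly empty boundary, then
\[
\int_\Sigma K=2\pi\chi(\Sigma)-\int_{\partial\Sigma}k_g\qquad\text{(Gauss--Bonnet)}.
\]
If $\Gamma\subset\R^3$ is a smooth closed curve with curvature $k\ge0$, then
$\int_\Gamma k\ge2\pi$ (Fenchel).

\begin{lemma}\label{lem-curv}
Let $G\subset\R^3$ be a bounded domain with smooth boundary $S$, and let $N_G$ be the number
of bounded components of $\R^3\setminus G$. Let $u\in C^\infty(\overline G)$ solve
\eqref{reg}, set $\varphi:=u|_S$, and assume that $\det A/w\in L^1(G)$. Then
\begin{equation}\label{curv}
\int_G\frac{\det A}{w}\,dx\le4\pi N_G\osc_S\varphi
+2\int_S\big(|\nabla^2\varphi|+|\cS|\,|\nabla\varphi|\big).
\end{equation}
\end{lemma}

\begin{proof}
By Sard's theorem, almost every $t$ is a regular value both of $u$ on $\overline G$ and of
$\varphi$ on $S$. For such $t$ the set $\Sigma_t:=\{x\in\overline G:u(x)=t\}$ is a compact
oriented surface with boundary $\Gamma_t:=\{\varphi=t\}$. By the maximum principle it is
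empty unless $\min\varphi\le t\le\max\varphi$.

\textbf{Step~1.} Closed components. Suppose that $\Sigma_t$ has $j$ components without
boundary. They lie in $G$, and they divide $\R^3$ into $j+1$ regions, of which $j$ are
bounded. If a bounded region were contained in $G$, the maximum principle would give
$u\equiv t$ in it. This is impossible for a regular value. Hence each bounded region meets
$\R^3\setminus G$, and so it contains a bounded component of that set. It follows that
$j\le N_G$. Each closed component has total curvature at most $4\pi$.

\textbf{Step~2.} Components with boundary. If $\Sigma$ is such a component, then
$\chi(\Sigma)\le1$, and Fenchel's inequality gives $2\pi\chi(\Sigma)\le\int_{\partial\Sigma}k$.
Since $|k_g|\le k$, we obtain $\int_\Sigma K\le2\int_{\partial\Sigma}k$. Together with Step~1
this shows
\begin{equation}\label{perlevel}
\int_{\Sigma_t}K\le4\pi N_G+2\int_{\Gamma_t}k .
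\end{equation}

\textbf{Step~3.} Integration in $t$. Let $\gamma$ be an arc length parametrization of a
component of $\Gamma_t$. The part of $\gamma''$ normal to $S$ has length
$|\cS(\gamma',\gamma')|$. The part tangential to $S$ is parallel to $\nabla\varphi$, and
differentiating $\varphi(\gamma)=t$ twice gives
$\nabla\varphi\cdot\gamma''=-\nabla^2\varphi(\gamma',\gamma')$. Therefore
\[
|\nabla\varphi|\,k\le|\nabla^2\varphi|+|\cS|\,|\nabla\varphi|\qquad\text{on }\Gamma_t .
\]
By \eqref{gauss} we have $\det A/w=wK$. We integrate \eqref{perlevel} over
$t\in[\min\varphi,\max\varphi]$ and apply the coarea formula in $G$ and on $S$. This yields
\eqref{curv}.
\end{proof}

\section{Higher differentiability of smooth solutions}

From now on $n=3$. We first pass to the limit $\delta\to0$ in Lemma~\ref{lem-identity} with
$s=-1$. We then derive an interior estimate that does not depend on $\eps$.

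\subsection{An integral identity}

Let $G$ be a bounded domain with smooth boundary $S$, and let $u\in C^\infty(\overline G)$
solve \eqref{reg}. We define
\begin{equation}\label{defIJ}
X_\delta:=\frac{D^2u\,Du-\Delta u\,Du}{(w^2+\delta^2)^{1/2}},\qquad
I:=\int_G\frac{|g|^2+ma^2}{w}\,dx,\qquad J:=\int_G\frac{\det A}{w}\,dx .
\end{equation}

\begin{lemma}\label{lem-integral}
We have $|D^2u|^2/w\in L^1(G)$, so that $I$ and $J$ are finite. Moreover,
\begin{gather}
I-2J=\lim_{\delta\to0}\int_SX_\delta\cdot\nn,\label{flux}\\
\int_G|DV(Du)|^2dx\le\int_G\frac{|D^2u|^2}{w}\,dx\le2\Lambda\,(I-2J)+(4\Lambda-2)\,J,
\label{hess}
\end{gather}
where in particular $V(Du)\in W^{1,2}(G,\R^3)$.
\end{lemma}

\begin{proof}
\textbf{Step~1.} Integrability. Let $W=(w^2+\delta^2)^{1/2}$. By Lemma~\ref{lem-identity}
and \eqref{hma}, on $\{w>0\}$ we have
\begin{equation}\label{divX}
\diverg X_\delta=\frac1W\Big[\,|A|^2-h^2+\Big(2-\frac{w^2}{W^2}\Big)\big(|g|^2+ma^2\big)\Big].
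\end{equation}
On $\{w=0\}$ we have $\diverg X_\delta=0$ almost everywhere, because $D^2u=0$ almost
everywhere there.

By \eqref{mbounds} there is $w_0>0$, depending on $\eps$ and $\Lambda$, such that
$\frac12\le m\le\frac32$ on $\{0<w\le w_0\}$. On this set $ma^2=h^2/m\ge\frac23h^2$. Since
$h^2\le2|A|^2$, the bracket in \eqref{divX} is at least
\[
|A|^2-\tfrac13h^2+|g|^2\ge\tfrac13|A|^2+|g|^2 .
\]
Also $a^2\le4h^2\le8|A|^2$, so the bracket is at least $c|D^2u|^2$. On $\{w>w_0\}$ the
function $\diverg X_\delta$ is bounded uniformly in $\delta$, and so is $X_\delta$ on
$\overline G$. The divergence theorem therefore bounds
$\int_{\{0<w\le w_0\}}|D^2u|^2/W\,dx$ independently of $\delta$. Monotone convergence gives
$|D^2u|^2/w\in L^1(G)$. The bound obtained here depends on $\eps$ and $u$, and we use it only
qualitatively.

\textbf{Step~2.} The identity. By Step~1 the functions $\diverg X_\delta$ have an integrable
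majorant, namely a multiple of $|D^2u|^2/w$. By \eqref{divX} and \eqref{gauss} they converge
almost everywhere to $(|g|^2+ma^2-2\det A)/w$. This proves \eqref{flux}.

\textbf{Step~3.} The full Hessian. From \eqref{gauss}, \eqref{hma} and
$m+\frac1m\le2\Lambda$ we obtain
\[
|D^2u|^2=-2\det A+(m^2+1)a^2+2|g|^2\le-2\det A+2\Lambda\big(|g|^2+ma^2\big).
\]
Hence $\int_G|D^2u|^2/w\,dx\le2\Lambda I-2J$, which is the second inequality in
\eqref{hess}. Finally, the smooth fields $W^{-1/2}Du$ converge uniformly to $V(Du)$ and
satisfy $|D(W^{-1/2}Du)|^2\le|D^2u|^2/W$. This gives $V(Du)\in W^{1,2}(G,\R^3)$ and the first
inequality.
\end{proof}

\subsection{An interior estimate}

The flux in \eqref{flux} and the right-hand side of \eqref{curv} grow only linearly in
$D^2u$. They can therefore be absorbed after averaging over radii.

\begin{proposition}\label{prop-interior}
Let $u\in C^\infty(\overline{B_{2r}})$ solve \eqref{reg}. Then
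\[
\int_{B_r}|DV(Du)|^2dx\le\frac{c\,\Lambda^2}{r^2}\int_{B_{2r}}|Du|\,dx .
\]
\end{proposition}

\begin{proof}
Let $r<R<2r$ and take $G=B_R$, so that $N_G=0$. On $\partial B_R$ we have
\[
|X_\delta|\le c|D^2u|,\qquad |\cS|\le\frac cR,\qquad
|\nabla^2\varphi|\le|D^2u|+\frac{cw}R .
\]
By \eqref{flux} and Lemma~\ref{lem-curv}, both $I-2J$ and $J$ are bounded from above by
$c\int_{\partial B_R}(|D^2u|+w/r)$. Both coefficients on the right-hand side of
\eqref{hess} are positive, and so
\begin{equation}\label{spheres}
\int_{B_R}\frac{|D^2u|^2}{w}\,dx\le c\Lambda\int_{\partial B_R}\Big(|D^2u|+\frac wr\Big).
\end{equation}
Let $\zeta(R):=\min\{1,2-R/r\}$, which we also regard as a radial function on $B_{2r}$. We
multiply \eqref{spheres} by $-(\zeta^2)'(R)=2\zeta(R)/r$ and integrate over $R\in(r,2r)$. With
Young's inequality we find
\begin{align*}
\int_{B_{2r}}\zeta^2\frac{|D^2u|^2}{w}\,dx
&\le\frac{c\Lambda}{r}\int_{B_{2r}}\zeta\Big(|D^2u|+\frac wr\Big)dx\\
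&\le\frac12\int_{B_{2r}}\zeta^2\frac{|D^2u|^2}{w}\,dx+\frac{c\Lambda^2}{r^2}\int_{B_{2r}}w\,dx .
\end{align*}
The first term on the right is finite by Lemma~\ref{lem-integral}, so it can be absorbed.
The first inequality in \eqref{hess}, applied in $B_r$, completes the proof.
\end{proof}

\section{Proof of the regularity result}

We can now remove the regularization.

\begin{theorem}\label{thm-main}
Let $F$ satisfy \eqref{assF} and let $u$ be a local minimizer in an open set
$\Omega\subset\R^3$. Then $V(Du)\in W^{1,2}_{\loc}(\Omega,\R^3)$, and for all concentric
balls $B_r\subset B_{2r}\Subset\Omega$
\[
\int_{B_r}|DV(Du)|^2dx\le\frac{c\,\Lambda^2}{r^2}\int_{B_{2r}}|Du|\,dx .
\]
\end{theorem}

\begin{proof}
Choose a ball $G$ with $B_{2r}\Subset G\Subset\Omega$, and let $\psi_\eps$ be the
mollification of $u$ at scale $\eps$. Jensen's inequality bounds
$\int_GF_\eps(D\psi_\eps)\,dx$ by the integral of $F_\eps(Du)$ over the $\eps$-neighbourhood
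of $G$. Since $F$ is doubling, that integral tends to $\int_GF(|Du|)\,dx$ by dominated
convergence. Thus Lemma~\ref{lem-approx} provides solutions
$u^\eps\in C^\infty(\overline G)$ of \eqref{reg} which converge to $u$ weakly in $W^{1,1}(G)$.

We have $|V(Du^\eps)|^2=|Du^\eps|$. Hence Proposition~\ref{prop-interior} shows that
$V(Du^\eps)$ is bounded in $W^{1,2}_{\loc}(G)$. Along a subsequence it converges to a field
$Z$, weakly in $W^{1,2}_{\loc}(G)$ and strongly in $L^2_{\loc}(G)$. It follows that
\[
Du^\eps=|V(Du^\eps)|\,V(Du^\eps)\to|Z|Z\qquad\text{in }L^1_{\loc}(G).
\]
Therefore $|Z|Z=Du$, that is, $Z=V(Du)$. The estimate of Proposition~\ref{prop-interior}
passes to the limit, by lower semicontinuity on the left and strong convergence on the
right.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-model}]
Estimate \eqref{est-model} is Theorem~\ref{thm-main} for $F(t)=t^p/p$. The field $Z=V(Du)$ is
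locally bounded. For $\sigma\ge-\frac12$ the map $Z\mapsto|Z|^{2\sigma+1}Z$ is of class
$C^1$, and hence
\[
|Du|^\sigma Du=|Z|^{2\sigma+1}Z\in W^{1,2}_{\loc}(\Omega,\R^3).
\]
The choice $\sigma=0$ gives $u\in W^{2,2}_{\loc}(\Omega)$ and $|D^2u|\le2|Z|\,|DZ|$. With
$w=|Du|$ we thus have
\begin{equation}\label{weighted}
\frac{|D^2u|^2}{w}\in L^1_{\loc}(\Omega),\qquad D^2u=0\ \text{ a.\,e. on }\{w=0\}.
\end{equation}

It remains to prove the higher integrability. Let $\Omega'\Subset\Omega''\Subset\Omega$, and
let $L$ be the $C^{0,\alpha}$-seminorm of $Du$ on $\Omega''$. There is $\kappa>0$ such that, for
every $x\in\Omega'$ with $w(x)>0$, the radius $\rho:=\kappa\,w(x)^{1/\alpha}$ satisfies
$B_\rho(x)\subset\Omega''$ and $L\rho^\alpha\le w(x)/2$. The function
\[
y\mapsto\frac{u(x+\rho y)-u(x)}{\rho\,w(x)}
\]
is $p$-harmonic in $B_1$. Its gradient has length between $\frac12$ and $\frac32$, and its
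$C^{0,\alpha}$-seminorm is at most $\frac12$. Schauder estimates for the equation in
non-divergence form give
\[
|D^2u(x)|\le C\frac{w(x)}{\rho}\le C\,w(x)^{-(1-\alpha)/\alpha},
\]
with constants independent of $x$. Consequently $|D^2u|^q\le C|D^2u|^2/w$ almost everywhere
in $\Omega'$, for $q=2+\frac{\alpha}{1-\alpha}$. The claim follows from \eqref{weighted}.
\end{proof}

\begin{remark}
The constant in \eqref{est-model} cannot stay bounded as $p\to\infty$. Consider the
$p$-harmonic functions in a ball centred at the origin which have the boundary values of
$u=|x_1|^{4/3}-|x_2|^{4/3}$. They converge uniformly to $u$, and their gradients are bounded in
$L^1$. With a bounded constant, the compactness argument in the proof of
Theorem~\ref{thm-main} would give $V(Du)\in W^{1,2}_{\loc}$. This would imply
$u\in W^{2,2}_{\loc}$, which is false.
\end{remark}

\section{Estimates up to the boundary and the infinity Laplacian}

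The factor $\Lambda$ entered only in \eqref{hess}, when we passed from $I$ to the full
Hessian. The bound \eqref{curv} involves nothing but the boundary values. To estimate $I$
independently of $p$ it is therefore enough to control the flux in \eqref{flux} without
second derivatives in the normal direction or mixed ones. This is done in the next lemma,
which does not use the equation.

\begin{lemma}\label{lem-flux}
Let $G\subset\R^3$ be a bounded domain with smooth boundary $S$. Let
$u\in C^\infty(\overline G)$ and $\varphi:=u|_S$. Then for all $\delta>0$
\[
\int_SX_\delta\cdot\nn\le C\Big(1+\int_Sw\Big),
\]
where $C$ depends only on $G$ and on an upper bound for $\|\varphi\|_{C^3(S)}$.
\end{lemma}

\begin{proof}
\textbf{Step~1.} A formula for the flux. Set $b:=Du\cdot\nn$, so that
$Du=\nabla\varphi+b\,\nn$ on $S$. We have
\[
D^2u\,\nabla\varphi\cdot\nn=\nabla\varphi\cdot\nabla b-\cS(\nabla\varphi,\nabla\varphi),
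\qquad
\Delta u=D^2u\,\nn\cdot\nn+\Delta_S\varphi+b\tr\cS .
\]
The terms containing $D^2u\,\nn\cdot\nn$ cancel in $X_\delta\cdot\nn$. With
$W=(w^2+\delta^2)^{1/2}$ we obtain
\begin{equation}\label{flux1}
X_\delta\cdot\nn
=\frac{\nabla\varphi\cdot\nabla b-b\,\Delta_S\varphi
-\cS(\nabla\varphi,\nabla\varphi)-b^2\tr\cS}{W}
\le\frac{\nabla\varphi\cdot\nabla b}{W}+C(1+w).
\end{equation}

\textbf{Step~2.} Integration by parts on $S$. Let $Q:=(|\nabla\varphi|^2+\delta^2)^{1/2}$ and
$\Theta:=\arsinh(b/Q)$. Since $W^2=Q^2+b^2$, we have
\[
\nabla\Theta=\frac{\nabla b}{W}-\frac{b\,\nabla Q}{QW}.
\]
Using $|b|\le W$, $|\nabla\varphi|\le Q$ and $|\nabla Q|\le|\nabla^2\varphi|$, we find
\[
\int_S\frac{\nabla\varphi\cdot\nabla b}{W}
\le-\int_S\Theta\,\Delta_S\varphi+\int_S|\nabla^2\varphi| .
\]
The elementary bound $|\arsinh y|\le c|y|^{1/4}$ and Young's inequality give
\begin{equation}\label{flux2}
|\Theta\,\Delta_S\varphi|\le c\,|\nabla^2\varphi|\,Q^{-1/4}w^{1/4}
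\le c\,\big(|\nabla^2\varphi|^2Q^{-1/2}+1+w\big).
\end{equation}

\textbf{Step~3.} The weighted integral of the data. Let $f_1,f_2,f_3$ be the Cartesian
components of $\nabla\varphi$. Then $|\nabla^2\varphi|^2\le\sum_i|\nabla f_i|^2$ and
$Q^2\ge f_i^2+\delta^2$. The function $\Psi(y):=\int_0^y(t^2+\delta^2)^{-1/4}dt$ satisfies
$|\Psi(y)|\le2|y|^{1/2}$. Hence
\[
\int_S|\nabla^2\varphi|^2Q^{-1/2}
\le\sum_i\int_S\Psi'(f_i)|\nabla f_i|^2
=-\sum_i\int_S\Psi(f_i)\,\Delta_Sf_i\le C .
\]
Together with \eqref{flux1} and \eqref{flux2} this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-infty}]
Throughout the proof, $C$ depends only on $\Omega$ and $\|\varphi\|_{C^3(\overline\Omega)}$.

\textbf{Step~1.} The regularized problem. Fix $2\le p<\infty$ and let $F(t)=t^p/p$, so that
$\Lambda=p-1$. Choose $\varphi_\eps\in C^\infty(\overline\Omega)$ with
$\varphi_\eps\to\varphi$ in $C^3(\overline\Omega)$ and
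$\|\varphi_\eps\|_{C^3}\le\|\varphi\|_{C^3}+1$. Let $u^\eps$ solve \eqref{reg} in $\Omega$ with
boundary values $\varphi_\eps$. In this step $w$, $\tau$, $I$ and $J$ refer to $u^\eps$ and
$G=\Omega$. Minimality gives
\[
\|\tau\|_{L^p(\Omega)}\le|\Omega|^{1/p}\big(1+\|D\varphi_\eps\|_{L^\infty}^2\big)^{1/2},
\]
and so $\|\tau\|_{L^2(\Omega)}\le C$ by H\"older's inequality.

Set $z^\eps:=w^{1/2}=|V(Du^\eps)|$, which lies in $W^{1,2}(\Omega)$ by
Lemma~\ref{lem-integral}. We have $Dw=(g,a)$ and $m=1+(p-2)w^2/\tau^2$. Therefore
\begin{equation}\label{Iz}
I=4\int_\Omega\Big(|Dz^\eps|^2+(p-2)\frac{(Du^\eps\cdot Dz^\eps)^2}{\tau^2}\Big)dx .
\end{equation}
Lemma~\ref{lem-curv}, identity \eqref{flux} and Lemma~\ref{lem-flux} give
\begin{equation}\label{IJglobal}
J\le C,\qquad I-2J\le C\Big(1+\int_{\partial\Omega}w\Big).
\end{equation}
For every $\eta>0$, the trace inequality for $z^\eps$ and \eqref{Iz} yield
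\[
\int_{\partial\Omega}w\le\eta\int_\Omega|Dz^\eps|^2dx+C_\eta\int_\Omega w\,dx
\le\frac\eta4\,I+C_\eta .
\]
Since $I$ is finite, a sufficiently small choice of $\eta$ in \eqref{IJglobal} gives $I\le C$.
It follows that $\int_{\partial\Omega}w\le C$ and $I-2J\le C$. From \eqref{hess}, \eqref{Iz}
and the Cauchy--Schwarz inequality we conclude
\begin{equation}\label{three}
\int_\Omega|Dz^\eps|^2dx+\frac1p\int_\Omega|DV(Du^\eps)|^2dx
+\sqrt{p-2}\int_\Omega|Du^\eps\cdot Dz^\eps|\,dx\le C .
\end{equation}

\textbf{Step~2.} The limit $\eps\to0$. Lemma~\ref{lem-approx} applies with
$\psi_\eps=u_p+\varphi_\eps-\varphi$, so $u^\eps\to u_p$ weakly in $W^{1,1}(\Omega)$. By
\eqref{three} the fields $V(Du^\eps)$ are precompact in $L^4(\Omega)$. Hence
$Du^\eps\to Du_p$ in $L^2(\Omega)$. Consequently $V(Du^\eps)\to V(Du_p)$ and
$z^\eps\to z_p:=|Du_p|^{1/2}$, both weakly in $W^{1,2}(\Omega)$. Moreover,
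$Du^\eps\cdot Dz^\eps\to Du_p\cdot Dz_p$ weakly in $L^1(\Omega)$. By lower semicontinuity,
\eqref{three} holds with $u_p$ and $z_p$ in place of $u^\eps$ and $z^\eps$. This proves (i).

\textbf{Step~3.} The limit $p\to\infty$. By \cite{BDM,Jensen}, the functions $u_p$ converge
uniformly to $u_\infty$, which is Lipschitz continuous. The functions $z_p$ are bounded in
$W^{1,2}(\Omega)$. Along a sequence $p\to\infty$ they converge to some $z\ge0$, weakly in
$W^{1,2}(\Omega)$, strongly in $L^4(\Omega)$ and almost everywhere. Thus $|Du_p|\to z^2$ in
$L^2(\Omega)$. Since $Du_p\to Du_\infty$ weakly in $L^2(\Omega)$, we get $|Du_\infty|\le z^2$
almost everywhere.

For the opposite inequality we use the logarithmic estimate for positive solutions, as in
\cite{LM}. Let $B=B_r(x_0)\Subset\Omega$ and $\eta>0$, and set
\[
\zeta(x):=r-|x-x_0|,\qquad v_p:=u_p-\min_{\overline B}u_\infty+\eta .
\]
For large $p$ we have $v_p\ge\eta/2$ in $B$. Testing \eqref{plap} in $B$ with
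$\zeta^pv_p^{1-p}$ and applying H\"older's inequality gives
\[
\Big\|\frac{\zeta\,|Du_p|}{v_p}\Big\|_{L^p(B)}\le\frac{p}{p-1}\,\|D\zeta\|_{L^p(B)}
=\frac{p}{p-1}\,|B|^{1/p}.
\]
For every fixed $\ell<\infty$, H\"older's inequality and Fatou's lemma now yield
$\|\zeta z^2/v_\infty\|_{L^\ell(B)}\le|B|^{1/\ell}$. Letting $\ell\to\infty$ and then
$\eta\to0$, we obtain
\[
(r-|x-x_0|)\,z(x)^2\le u_\infty(x)-\min_{\overline B}u_\infty
\qquad\text{for a.\,e. }x\in B .
\]
Suppose that $x_0$ is a Lebesgue point of $z^2$ and that $u_\infty$ is differentiable at
$x_0$. Then
\[
z(x_0)^2\le\lim_{r\to0}\frac1r\Big(u_\infty(x_0)-\min_{\overline{B_r(x_0)}}u_\infty\Big)
=|Du_\infty(x_0)| .
\]
Almost every point has both properties, and hence $z=|Du_\infty|^{1/2}$. The first claim in
(ii) follows from (i) by lower semicontinuity.

Finally, $\|Du_p\|_{L^2}\to\|Du_\infty\|_{L^2}$, so $Du_p\to Du_\infty$ strongly in
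$L^2(\Omega)$. Therefore $Du_p\cdot Dz_p\to Du_\infty\cdot Dz$ weakly in $L^1(\Omega)$. By
Step~2 the $L^1$-norm of $Du_p\cdot Dz_p$ is at most $C(p-2)^{-1/2}$. We conclude that
$Du_\infty\cdot Dz=0$ almost everywhere.
\end{proof}

\begin{remark}
Since $Du_\infty$ is bounded, Theorem~\ref{thm-infty} gives $|Du_\infty|^\beta\in W^{1,2}(\Omega)$
for all $\beta\ge\frac12$. In particular, the infinity Laplace equation holds almost
everywhere in the form $Du_\infty\cdot D|Du_\infty|^2=0$. The regularity of $\varphi$ was used
in Lemmas~\ref{lem-curv} and~\ref{lem-flux}. On an interior sphere the right-hand side of
\eqref{curv} contains second derivatives of $u_p$, for which we have no bound independent of
$p$. This is why the argument does not cover arbitrary infinity harmonic functions.
\end{remark}

\end{document}
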